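\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\newtheorem{rem}[df]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diag}{diag}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title[Uniform bounds for level structures]{Nilpotent Higgs fields and uniform bounds for level structures on variations of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We use lower bounds for the moment map of a Higgs field to bound level structures. We prove: (i) a non-constant integral variation of Hodge structure of rank $r$ on a curve of gonality $d$ has level at most $1+Cd^{C}$, where $C$ depends only on $r$, whatever the weight and the number of singular points; (ii) the Satake compactification of $\mathcal A_g(N)$ is Kobayashi hyperbolic, with all subvarieties of general type, exactly when $N\geq 7$.
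\end{abstract}
\maketitle

\section{Introduction}
The curvature of a Hodge bundle is a moment map evaluated at the Higgs field. Li \cite{Li} combined this with Ness's theorem on the minimum of the moment map along an orbit and obtained sharp curvature bounds. This paper applies the same principle to a different question: how large can a level structure be on a given base?

A \textit{variation} will mean a polarizable variation of Hodge structure, of any weight, on a local system of free $\Z$-modules. It is \textit{constant} if its Higgs field vanishes. It has \textit{level $N$} if its monodromy is trivial modulo $N$.

The first problem is uniform boundedness. For a non-isotrivial principally polarized abelian variety over the function field of a complex curve, the level is bounded in terms of the dimension and the genus. This is due to Nadel \cite{Nadel} in genus at most one, to Noguchi \cite{Noguchi} when there are singular fibers, and to Hwang and To \cite{HwangTo} in general. We prove such a bound for arbitrary variations.

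The second problem is to find the exact level at which Siegel modular varieties become hyperbolic. We show that it is $7$ in every dimension.

\subsection{Variations over Riemann surfaces}
The gonality of a compact Riemann surface is the least degree of a non-constant map to $\mathbb P^1$. Our main result is the following.

\begin{thm}\label{MainIntro}(Theorem \ref{Main})
For each $r$ there is a constant $C=C(r)$ with the following property. Let $X$ be a compact Riemann surface of gonality $d$, let $S\subset X$ be finite, and let $\mathbb V$ be a non-constant variation of rank $r$ on $X\setminus S$. Then some element of the monodromy group has spectral radius in $(1,Cd^{C}]$. If $\mathbb V$ has level $N$, then
\[N\leq 1+Cd^{C}.\]
\end{thm}

The theorem applies to the $k$-th cohomology of any smooth projective family over $X\setminus S$ whose monodromy in that degree is infinite. The bound then depends only on the Betti number $b_k$ and on $d$.

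For large level, the same method excludes entire curves. It also removes the number of singular points from the Arakelov inequality.

\begin{thm}\label{EntireIntro}(Theorem \ref{Entire})
For each $r$ there are constants $N_0$ and $C$ such that the following holds for variations of rank $r$ and level $N\geq N_0$.\\
(1) Such a variation on the complement of a closed discrete subset of $\C$ is constant.\\
(2) Suppose such a variation on $X\setminus S$ is non-constant, where $X$ is compact of genus $q$ and $S$ is finite. Then the canonical extension of the Griffiths line bundle $\bigotimes_p\det F^p$ has degree at most $C(2q-2)$.
\end{thm}

Pulling back a variation to an entire curve gives at once:

\begin{cor}\label{NadelIntro}
Let $U$ be a smooth quasi-projective variety carrying a variation of rank $r$ and level $N\geq N_0(r)$ whose period map has discrete fibers. Then every non-constant entire curve in a projective compactification of $U$ lies in the boundary.
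\end{cor}

\begin{rem}
(1) The closest earlier result is due to Brunebarbe \cite{Bru2}. For a fixed variety with a quasi-finite period map, he shows that the least gonality of a curve in the cover of level $p$ tends to infinity with $p$. For the hyperbolicity of such covers see also Deng \cite{Deng}. The required level depends on the variety. This yields uniform bounds when all period maps factor through one variety, as for abelian varieties. There is no such variety for a general period domain, and to our knowledge no uniform bound was known in that case, even for $X=\mathbb P^1$.\\
(2) Litt \cite{Litt} and Kadets and Litt \cite{KadetsLitt} bound $\ell$-power levels of local systems of geometric origin. Their bounds are independent of the rank, but depend on $\ell$ and on the punctured curve. Ours depend on the rank and the gonality only.\\
(3) For abelian varieties much stronger results on torsion points are known; see Bakker and Tsimerman \cite{BT} and Looper and Yap \cite{LooperYap}.\\
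(4) A power of $d$ is necessary in Theorem \ref{MainIntro}, since the modular curve $X(N)$ has gonality at most $N^3$.
\end{rem}

\subsection{Siegel modular varieties}
Let $\mathcal A_g(N)$ be the moduli space of principally polarized abelian varieties of dimension $g$ with a symplectic level $N$ structure. Let $\mathcal A_g(N)^*$ be its Satake compactification.

\begin{thm}\label{SiegelIntro}(see Section \ref{Siegel})
For every $g\geq1$ the following are equivalent:\\
(1) $N\geq7$;\\
(2) $\mathcal A_g(N)^*$ is Kobayashi hyperbolic;\\
(3) every subvariety of $\mathcal A_g(N)^*$ is of general type.
\end{thm}

\begin{rem}
(1) Nadel \cite{Nadel} excluded entire curves off the boundary for $N\geq\max\{28,g(g+1)/2\}$. Rousseau \cite{Rousseau} proved hyperbolicity modulo the boundary for $N>6g$.\\
(2) The subvarieties of $\mathcal A_g(N)$ were shown to be of general type for $N>12g$ by Brunebarbe \cite{Bru1} and for $N>6g$ by Cadorel \cite{Cadorel}; see also \cite{Bru2}.\\
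(3) We do not prove a uniform general type statement in higher weight.
\end{rem}

\subsection*{Organization of the paper}
Section \ref{Algebraic} contains the moment map inequalities. Section \ref{Isoperimetric} turns the nilpotent one into an isoperimetric inequality for domains of bounded area. Theorems \ref{MainIntro} and \ref{EntireIntro} are deduced in Section \ref{Surfaces}. Section \ref{Weight} constructs a weight on Siegel space, and Section \ref{Siegel} proves Theorem \ref{SiegelIntro}. The last two sections do not depend on Sections \ref{Isoperimetric} and \ref{Surfaces}.

\section{Algebraic Inequalities}\label{Algebraic}
For a complex matrix $A$ we write $|A|^2=\tr(AA^*)$, and $\|A\|$ for the operator norm.

\subsection{Nilpotent matrices}
The moment map for conjugation is $[A,A^*]/|A|^2$. The following bound is derived in \cite[Proposition 2.5]{Li} from the theorem of Ness \cite{Ness}.

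\begin{lem}\label{NessLi}
A nilpotent $r\times r$ matrix $A$, $r\geq2$, satisfies
\[|[A,A^*]|^2\geq\frac{12}{r(r^2-1)}|A|^4.\]
\end{lem}

We use it in the following form. Put $\kappa=\sqrt{3r(r^2-1)}$.

\begin{lem}\label{Normal}
If $A$ is nilpotent and $B$ is normal, then $|A|\leq\kappa|A-B|$.
\end{lem}
\begin{proof}
Let $E=A-B$. We may assume $|E|\leq|A|$, so that $|B|\leq2|A|$. Since $[A,A^*]=[E,A^*]+[B,E^*]$, we get $|[A,A^*]|\leq6|E||A|$. Now apply Lemma \ref{NessLi}.
\end{proof}

\subsection{Tuples of symmetric matrices}
This subsection is needed only in Section \ref{Siegel}. Let $U$ be a vector space of dimension $g$ over a field $F\supset\C$. A \textit{weighted flag} is a flag $0=U_0\subsetneq\dots\subsetneq U_l=U$ with rational weights $a_1>\dots>a_l$. Put $\gr_j=U_j/U_{j-1}$ and $|a|^2=\sum_ja_j^2\dim\gr_j$.

The flag is \textit{compatible} with $A\in(S^2U)^n$ if every component of $A$ lies in $\sum_{a_i+a_j\geq1}U_i\cdot U_j$. In that case $A$ has a graded part
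\[A^0\in R^0:=\Big(\bigoplus_{i\leq j,\ a_i+a_j=1}\gr_i\cdot\gr_j\Big)^n.\]
We use the algebraic form of Ness's theorem for the action of $GL(U)$.

\begin{lem}\label{Kempf}(Kempf \cite{Kempf}, Ness \cite{Ness}, Ramanan--Ramanathan \cite{RR})
Let $A\neq0$. Over $\overline F$ there is a unique compatible weighted flag minimizing $|a|$, and it is defined over $F$. For this flag there are an integer $k>0$ with all $ka_j\in\Z$ and a homogeneous polynomial $P$ on $R^0$, with complex coefficients in bases of the $\gr_j$, such that $P(A^0)\neq0$ and
\begin{equation}\label{Semi}
P(\ell x)=\prod_j\det(\ell_j)^{ka_j}\,P(x)\quad\text{for all }\ell=(\ell_j)\in\prod_jGL(\gr_j).
\end{equation}
\end{lem}

Replacing negative weights by $0$ preserves compatibility, so $a_l\geq0$. The trivial flag with weight $1/2$ is compatible, so $|a|^2\leq g/4$. Taking $\ell_j=t^{ka_j}$ in (\ref{Semi}) shows that the degree $m$ of $P$ is
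\begin{equation}\label{Degree}
m=k|a|^2\leq kg/4.
\end{equation}
After replacing $P$ by a power, we assume that $4$ divides $k$.

The group $GL_n$ acts on the index of the tuple, and hence on the space $\mathcal P$ of polynomials satisfying (\ref{Semi}). The evaluation map $R^0\to\mathcal P^*$ is equivariant. Moreover $\mathcal P^*$ is a polynomial representation of degree $m$, so its irreducible summands occur in $(\C^n)^{\otimes m}$. Projecting to one of them, we obtain a $GL_n$-equivariant polynomial map
\begin{equation}\label{Covariant}
Q:R^0\longrightarrow(\C^n)^{\otimes m},\qquad Q(A^0)\neq0,
\end{equation}
whose components satisfy (\ref{Semi}).

\begin{lem}\label{TwoBounds}
Let $F=\C$ and fix a weighted flag.\\
(i) Give $U$ a Hermitian metric, and let $\hat a$ act by $a_j$ on $U_j\cap U_{j-1}^\perp$. If the flag is compatible with $A\in S^2U$, then $\tr(\hat aAA^*)\geq\frac12|A|^2$.\\
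(ii) Suppose $x(z)\in R^0$ satisfies $x(z)=(B/z,0,\dots,0)+O(1)$ as $z\to0$, with $\rk B\leq s$. If $P$ satisfies (\ref{Semi}), then $P(x(z))=O(|z|^{-ks/4})$.
\end{lem}
\begin{proof}
For (i), take a unitary eigenbasis of $\hat a$ with eigenvalues $\alpha_p$. By symmetry of $A$ the trace equals $\frac12\sum(\alpha_p+\alpha_q)|A_{pq}|^2$. Compatibility says that $A_{pq}=0$ unless $\alpha_p+\alpha_q\geq1$.

For (ii), the image $W$ of $B$ is a graded subspace $\bigoplus W_j$, and $B\in S^2W$. Since $B$ is symmetric, the parts of $W$ of weights $\alpha$ and $1-\alpha$ have the same dimension. Hence $\sum a_j\dim W_j=\frac12\dim W$. Let $\ell$ act by $z^{1/2}$ on $W$ and trivially on a graded complement. Then $\ell x(z)$ is bounded, and $|P(\ell x(z))|=|z|^{k\dim W/4}|P(x(z))|$.
\end{proof}

\section{An isoperimetric inequality for the Hodge metric}\label{Isoperimetric}
Let $\mathbb V$ be a variation of rank $r\geq2$ on a Riemann surface $X^\circ$, with monodromy in $\Gamma\subset GL_r(\Z)$. Throughout this section we fix $\sigma\geq1$ and assume:
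\begin{equation}\tag{$H_\sigma$}
\text{every element of $\Gamma$ of spectral radius at most $e^\sigma$ is unipotent.}
\end{equation}
In particular $\Gamma$ is torsion-free. The constants $c_i$, $K$, $\eta$, $\delta$ below are positive and depend only on $r$.

Let $h$ be the Hodge metric. The flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is unitary and preserves the Hodge decomposition. The Higgs field $\theta$ is holomorphic and lowers the Hodge degree by one, and $F_\nabla+[\theta,\theta^*]=0$. Locally $\theta=A\,dz$ with $A$ nilpotent. Lengths $L$ and areas on $X^\circ$ refer to the pseudo-metric $|A|^2|dz|^2$. A \textit{domain} is a compact subsurface with piecewise smooth boundary, not necessarily connected.

Let $\mathcal X$ be the space of inner products on $\R^r$, with the invariant metric $\frac18\tr(h^{-1}dh)^2$, and let $M=\Gamma\backslash\mathcal X$. The Hodge metric defines a map $f:X^\circ\to M$. It preserves lengths, because $h^{-1}dh=-2(\theta+\theta^*)$ and $\tr A^2=0$. Along a path of length $t$ in $\mathcal X$, the norm of a fixed vector changes by a factor of at most $e^{2t}$.

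We prove a linear isoperimetric inequality for two kinds of domains, and then cut a general domain into pieces of these kinds.

\subsection{Domains of small diameter}
Put $R=\sigma/(4r^2)$.

\begin{lem}\label{Ball}
If $f$ maps a domain $\Omega$ into an open ball of radius $R$, then $\Area(\Omega)\leq c_1L(\partial\Omega)$.
\end{lem}
\begin{proof}
We may assume that $\Omega$ is connected. Lift the center of the ball to $h_0\in\mathcal X$. Up to conjugacy, the monodromy of $\Omega$ lies in the group $\Gamma_0$ generated by the symmetric set
\[\Sigma=\{\gamma\in\Gamma:\dist(h_0,\gamma h_0)\leq2R\}\ni1.\]
A product of $r^2$ elements of $\Sigma$ has norm at most $e^{4Rr^2}=e^\sigma$ for $h_0$. By $(H_\sigma)$ it has trace $r$.

The affine spans of $\Sigma^0\subset\Sigma^1\subset\Sigma^2\subset\cdots$ increase strictly until they stabilize, so the affine span of $\Sigma^{r^2}$ contains $\Gamma_0$. Thus all powers of all elements of $\Gamma_0$ have trace $r$, and these elements are unipotent. By Kolchin's theorem, $\Gamma_0$ is upper unitriangular in some basis $e_1,\dots,e_r$. Hence the Busemann function
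\[b=\sum_{j=1}^{r-1}\log|e_1\wedge\dots\wedge e_j|_h^2\]
is single-valued on $\Omega$.

A flat section $w$ of an exterior power satisfies $\nabla w=-(\theta+\theta^*)w$. Therefore
\[\partial_z|w|^2=-2\langle Aw,w\rangle,\qquad\partial_z\partial_{\bar z}|w|^2=2|Aw|^2+2|A^*w|^2.\]
At a given point, write $A$ in a unitary basis adapted to the flag defined by the $e_j$. These formulas give $|\partial_zb|\leq2r^{3/2}|A|$ and
\[\partial_z\partial_{\bar z}b=2\sum_{p,q}|p-q|\,|A_{pq}|^2\geq2|A-\diag A|^2\geq2\kappa^{-2}|A|^2,\]
where the last step is Lemma \ref{Normal}. The divergence theorem finishes the proof.
\end{proof}

\subsection{Thin domains}
The manifold $M$ can be collapsed, so a domain of small area can have large diameter. To treat such domains we use that area is the curvature of a line bundle.

Number the non-zero Hodge summands $H_1,H_2,\dots$ by increasing Hodge degree, and put $\Lambda=\bigotimes_j(\det H_j)^j$. Since $A$ maps $H_j$ into $H_{j-1}$, the curvature of $\nabla$ on $\Lambda$ is $|A|^2dz\wedge d\bar z$. For a closed curve $c$, write the holonomy of $\Lambda$ along $c$ as $e^{i\varphi(c)}$ with $\varphi(c)\in(-\pi,\pi]$. By Stokes' theorem, every domain $\Omega$ satisfies
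\begin{equation}\label{Stokes}
2\Area(\Omega)\equiv\sum_{c\subset\partial\Omega}\varphi(c)\pmod{2\pi},
\end{equation}
where the sum is over the oriented boundary components.

\begin{lem}\label{Holonomy}
There is $c_2\geq2$ such that $|\varphi(c)|\leq c_2L(c)$ whenever $L(c)\leq1/2$. If $\Area(\Omega)\leq1$ and $L(\partial\Omega)\leq1/c_2$, then (\ref{Stokes}) is an equality of real numbers.
\end{lem}
\begin{proof}
Let $T$ and $U$ be the holonomies along $c$ of the flat connection and of $\nabla$. The two connections differ by $\theta+\theta^*$, so
\[\|U^{-1}T-1\|\leq e^{2L(c)}-1\leq4L(c).\]
In particular $\|T\|\leq e$, and $T$ is unipotent by $(H_\sigma)$. Apply Lemma \ref{Normal} to the nilpotent matrix $T-1$ and the normal matrix $U-1$. We get
\[|U-1|\leq(\kappa+1)|T-U|\leq4\sqrt r(\kappa+1)L(c).\]
Since $e^{i\varphi(c)}=\prod_j\det(U|H_j)^j$ with $j\leq r$, the first claim follows. Under the assumptions of the second claim, the two sides of (\ref{Stokes}) differ by at most $3<2\pi$.
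\end{proof}

The curvature of $M$ is bounded in terms of $r$. By the Bishop--Gromov inequality there is $K$ such that a $1$-separated subset of $M$ has at most $K$ points in any closed ball of radius $10$. Put
\[\eta_1=\frac1{3c_2},\qquad\eta=\frac{\eta_1}{2K+1}.\]

\begin{df}
A domain $\Omega$ is \textbf{thin} if $\Area(\Omega\cap f^{-1}(B))\leq\eta$ for every closed ball $B\subset M$ of radius $5$.
\end{df}

For $p\in M$, choose a smooth $2$-Lipschitz function on $M$ within $1$ of $\dist(p,\cdot)$, and let $u_p$ be its pullback by $f$. The coarea formula gives
\begin{equation}\label{Coarea}
\int_s^{s'}L(\Omega\cap\{u_p=t\})\,dt\leq2\Area(\Omega\cap\{s<u_p\leq s'\}).
\end{equation}
We only cut along regular levels which are transverse to the curves already present and avoid their corners and crossings. By Sard's theorem, almost every level is of this kind.

\begin{lem}\label{Thin}
A thin domain $\Omega$ satisfies $\Area(\Omega)\leq c_3L(\partial\Omega)$.
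\end{lem}
\begin{proof}
Take a maximal $1$-separated set $\{p_i\}\subset M$ and write $u_i=u_{p_i}$. Every point of $\Omega$ satisfies $u_i\leq2$ for some $i$. By (\ref{Coarea}), we can choose $t_i\in(3,4)$ so that $Z_i=\Omega\cap\{u_i=t_i\}$ has length at most $2\eta$. Put $Q_i=\Omega\cap\{u_i\leq t_i\}$. Only finitely many $Q_i$ are non-empty. Each has area at most $\eta$ and meets at most $K$ of the $Q_j$, itself included.

We first discard the places where the boundary is long. Call $i$ \textit{bad} if $L(\partial\Omega\cap Q_i)>\eta$. There are at most $KL(\partial\Omega)/\eta$ bad indices. Let $\Omega'$ be the domain of points of $\Omega$ where $u_i\geq t_i$ for all bad $i$. Then
\begin{equation}\label{Discard}
\Area(\Omega)\leq\Area(\Omega')+KL(\partial\Omega),\qquad L(\partial\Omega')\leq(2K+1)L(\partial\Omega).
\end{equation}

Consider the finite graph $Z=\partial\Omega'\cup\bigcup_j(Z_j\cap\Omega')$. For every $i$, the set $\partial\Omega\cap\Omega'\cap Q_i$ has length at most $\eta$; it is finite if $i$ is bad. Hence
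\[L(Z\cap Q_i)\leq2K\eta+\eta=\eta_1.\]
A path from $\{u_i\leq2\}$ to $Z_i$ has length at least $1/2>\eta_1$. So each component of $Z$ lies in some $Q_i$, and has length at most $\eta_1$. Each component of $\Omega'\setminus Z$ also lies in some $Q_i$, since it meets no $Z_i$.

Take a narrow regular neighborhood of $Z$ in $\Omega'$. Because $Z$ contains $\partial\Omega'$, the frontier of this neighborhood is a union of disjoint closed curves in the interior of $\Omega'$. We take these curves to run parallel to the edges of $Z$. They cut $\Omega'$ into domains, one for each component of $Z$ and one for each component of $\Omega'\setminus Z$.

The boundary of each of these domains follows edges lying in a single $Q_i$, each edge at most twice. If the neighborhood is narrow enough, each domain therefore has area at most $1$ and boundary length at most $3\eta_1=1/c_2$. So Lemma \ref{Holonomy} applies to all of them. When we add the resulting equalities, the interior curves cancel, and we obtain
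\[2\Area(\Omega')=\sum_{c\subset\partial\Omega'}\varphi(c)\leq c_2L(\partial\Omega').\]
Together with (\ref{Discard}), this proves the lemma.
\end{proof}

\subsection{Domains of bounded area}
The cutting procedure below is the region growing argument from graph partitioning; see Leighton and Rao \cite{LR}.

\begin{prop}\label{SmallSets}
There are constants $c_4,c_5,\delta$ such that every domain with $\Area(\Omega)\leq c_4e^{\delta\sigma}$ satisfies
\[\Area(\Omega)\leq c_5L(\partial\Omega).\]
\end{prop}
\begin{proof}
Let $c=\max\{c_1,c_3\}$ and $\epsilon=1/(4c)$. Define $c_4$ and $\delta$ by the identity $c_4e^{\delta\sigma}=\eta e^{\epsilon(R-7)/2}$.

Suppose that $\Omega$ is not thin. Then $R>7$, and there is $p\in M$ such that $a(t)=\Area(\Omega\cap\{u_p\leq t\})$ satisfies $a(6)>\eta$. Put $l(t)=L(\Omega\cap\{u_p=t\})$. By (\ref{Coarea}), $a'\geq l/2$ almost everywhere. If $l>\epsilon a$ held almost everywhere on $(6,R-1)$, we would get $a(R-1)>\eta e^{\epsilon(R-7)/2}$, against the assumption.

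So we can cut at a level $t\in(6,R-1)$ with $l(t)\leq\epsilon a(t)$. The piece $\Omega\cap\{u_p\leq t\}$ has area greater than $\eta$, and Lemma \ref{Ball} applies to it. Remove this piece and repeat with the remainder.

After finitely many steps the remainder is thin or empty. The cuts have total length at most $\epsilon\Area(\Omega)$. Adding the inequalities of Lemmas \ref{Ball} and \ref{Thin} over all the pieces gives
\[\Area(\Omega)\leq c\big(L(\partial\Omega)+2\epsilon\Area(\Omega)\big).\]
Hence we can take $c_5=2c$.
\end{proof}

\section{Variations of Hodge structure on Riemann surfaces}\label{Surfaces}
Let $X$ be a Riemann surface, let $S\subset X$ be closed and discrete, and let $\mathbb V$ be a variation of rank $r$ on $X\setminus S$. Variations of rank one are constant, so we assume $r\geq2$.

The pseudo-metric $|A|^2|dz|^2$ has curvature bounded above by a negative constant \cite[Proposition 3.3]{Li}. By the Ahlfors lemma, near a point of $S$ it is at most a multiple of the Poincar\'e metric of a punctured disc. So the area is locally finite on $X$, and the lengths of small circles around points of $S$ tend to zero. Therefore Proposition \ref{SmallSets} also holds for domains in $X$ whose boundary avoids $S$.

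The next step is a form of Ahlfors' length--area method. Write $\Delta(z,\rho)\subset\C$ for the disc of center $z$ and radius $\rho$.

\begin{prop}\label{Schwarz}
Assume $(H_\sigma)$ with $\sigma\geq1$. Let $d\geq1$, put $a_0=10c_5^2d$, and suppose that
\begin{equation}\label{Large}
289\,a_0\leq c_4e^{\delta\sigma}.
\end{equation}
(i) If $\varpi:X\to\Delta(0,\rho_0)$ is proper and holomorphic of degree $d$, then $\varpi^{-1}(\Delta(0,\rho_0/4))$ has area at most $a_0$.\\
(ii) If $\varpi:X\to\C$ is proper and holomorphic of degree $d$, then $\mathbb V$ is constant.
\end{prop}
\begin{proof}
Let $\mu$ be the pushforward of the area measure. Fix a center $z$, put $a(t)=\mu(\Delta(z,t))$, and let $l(t)$ be the length of $\varpi^{-1}(\partial\Delta(z,t))$. The Cauchy--Schwarz inequality gives $l(t)^2\leq2\pi d\,t\,a'(t)$ almost everywhere. As long as $a(t)\leq c_4e^{\delta\sigma}$, Proposition \ref{SmallSets} gives $a\leq c_5l$ almost everywhere. Integrating $a'/a^2$, we find for $\rho<\rho'$ that
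\begin{equation}\label{LengthArea}
a(\rho')\leq c_4e^{\delta\sigma}\quad\Longrightarrow\quad a(\rho)\leq\frac{2\pi c_5^2d}{\log(\rho'/\rho)}.
\end{equation}
For $\rho'=2\rho$ the last quantity is less than $a_0$.

For (i), after shrinking $\rho_0$ slightly we may assume that $\mu$ is finite. Put $e(z)=\rho_0-|z|$. For $0<s\leq1/4$, consider the statement
\begin{equation}\tag{$*_s$}
\mu\big(\Delta(z,s\,e(z))\big)\leq a_0\quad\text{for all }z\in\Delta(0,\rho_0).
\end{equation}
It holds for small $s$, because $\mu$ has no atoms.

Assume $(*_{s/2})$. The disc $\Delta(z,2s\,e(z))$ is covered by $17^2=289$ discs of radius $s\,e(z)/4$ with centers $w$ inside it. These centers satisfy $e(w)\geq e(z)/2$, so each small disc has mass at most $a_0$. Now (\ref{Large}) and (\ref{LengthArea}) give $(*_s)$. By induction $(*_{1/4})$ holds, and this proves (i).

For (ii), apply (i) over larger and larger discs to get $\mu(\C)\leq a_0$. The preimages of these discs may be disconnected, but connectedness was not used above. Letting $\rho'\to\infty$ in (\ref{LengthArea}) gives $\mu=0$, that is, $\theta=0$.
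\end{proof}

\begin{lem}\label{Congruence}
If $\gamma\in GL_r(\Z)$ is congruent to $1$ modulo $N$ and is not unipotent, then its spectral radius is at least $N-1$.
\end{lem}
\begin{proof}
The integer matrix $(\gamma-1)/N$ is not nilpotent, so it has an eigenvalue of modulus at least $1$.
\end{proof}

\begin{thm}\label{Main}
Let $X$ be compact of gonality $d$, and let $\mathbb V$ be non-constant. Then some monodromy element has spectral radius in $(1,Cd^C]$, where $C=C(r)$. If $\mathbb V$ has level $N$, then $N\leq1+Cd^C$.
\end{thm}
\begin{proof}
Pass to the cover of $X\setminus S$ which trivializes the monodromy modulo $3$. Its compactification has a map to $\mathbb P^1$ of degree $d'\leq3^{r^2}d$. Removing the fiber over $\infty$ gives a proper map to $\C$.

Let $\sigma\geq1$ be the least number satisfying (\ref{Large}) for the degree $d'$. Then $e^\sigma\leq Cd^C$ for a suitable $C=C(r)$. By Proposition \ref{Schwarz}(ii), $(H_\sigma)$ fails on the cover. So there is a monodromy element $\gamma\equiv1\pmod3$ which is not unipotent and has spectral radius at most $e^\sigma$. By Lemma \ref{Congruence} this radius is at least $2$. If $\mathbb V$ has level $N$, it is also at least $N-1$.
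\end{proof}

\begin{thm}\label{Entire}
There are $N_0$ and $C$ depending only on $r$ such that the following holds when $\mathbb V$ has level $N\geq N_0$.\\
(1) If $X=\C$, then $\mathbb V$ is constant.\\
(2) If $X$ is compact of genus $q$ and $\mathbb V$ is non-constant, then the Griffiths line bundle has degree at most $C(2q-2)$.
\end{thm}
\begin{proof}
By Lemma \ref{Congruence}, $(H_\sigma)$ holds with $e^\sigma=N-2$. Choose $N_0\geq5$ so that (\ref{Large}) holds for $d=1$. Then (1) is Proposition \ref{Schwarz}(ii).

In (2) we have $q\geq2$ by (1). Pull $\mathbb V$ back to the universal cover of $X$. By Proposition \ref{Schwarz}(i), every hyperbolic disc of a certain fixed radius has Hodge area at most $10c_5^2$. Let $v_0$ be the hyperbolic area of such a disc. Integrating over its center in a fundamental domain gives
\[v_0\Area(X)\leq10c_5^2\cdot2\pi(2q-2).\]

The local monodromies are quasi-unipotent by Borel's theorem \cite{Schmid}, and hence unipotent by Lemma \ref{Congruence}. In this case the degree of the canonical extension is the integral of the Chern form of the Hodge metric \cite{CKS}. For the Griffiths line bundle this integral is $\Area(X)/\pi$.
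\end{proof}

\section{A weight on Siegel space}\label{Weight}
Let $\mathbb H_g$ be the Siegel upper half space. Write $Y=\operatorname{Im}\tau$ and $\omega=-i\partial\bar\partial\log\det Y$. We construct an invariant function $\Psi$ which grows quickly at the cusps and satisfies $i\partial\bar\partial\Psi\leq\omega$. For $g=1$ it is supported on the standard disjoint horoballs, in the spirit of the volume estimates of \cite{HwangTo,BT}. In higher rank the horoballs overlap, and we replace them by the canonical polygon of Stuhler \cite{Stuhler} and Grayson \cite{Grayson}.

Give the lattice $\Z^{2g}\cong\Z^g+\tau\Z^g\subset\C^g$ the metric $x^*Y^{-1}x$. For a primitive sublattice $W$, let $\deg_\tau W$ be minus the logarithm of its Gram determinant. Let $\Pi_\tau$ be the least concave function on $[0,2g]$ with $\Pi_\tau(\rk W)\geq\deg_\tau W$ for all $W$. It depends continuously on $\tau$. By \cite{Stuhler,Grayson}, each vertex of this polygon is attained by exactly one primitive sublattice, and these sublattices form a flag.

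The symplectic form identifies the lattice isometrically with its dual, so $\deg_\tau W^\perp=\deg_\tau W$. Thus $\Pi_\tau$ vanishes at $0$ and $2g$, is symmetric about $g$, and is non-decreasing on $[0,g]$. A vertex sublattice $W$ of rank at most $g$ is contained in the vertex sublattice $W^\perp$, so it is isotropic. Define
\[\phi(t)=e^t-1-t,\qquad\Psi(\tau)=\int_0^g\phi(\Pi_\tau'(x))\,dx.\]
The function $\Psi$ is non-negative and $Sp(2g,\Z)$-invariant.

\begin{prop}\label{Psi}
(i) The function $-\log\det Y-\Psi$ is continuous and plurisubharmonic.\\
(ii) For $0<\epsilon<1$ there is $C_\epsilon$ such that every primitive sublattice $W$ of rank $s$, with $1\leq s\leq g$, satisfies
\[\Psi(\tau)\geq(1-\epsilon)\,s\,e^{(\deg_\tau W)/s}-sC_\epsilon.\]
\end{prop}
\begin{proof}
For (ii), Jensen's inequality on $[0,s]$ gives $\Psi\geq s\phi(\Pi_\tau(s)/s)$. It remains to note that $\phi(t)\geq(1-\epsilon)e^t-C_\epsilon$.

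For (i), let $\mathcal W$ be a flag $0=W_0\subsetneq\dots\subsetneq W_l$ of primitive isotropic sublattices, where $l=0$ is allowed. Put
\[n_j=\rk W_j,\qquad s_j=n_j-n_{j-1},\qquad\mu_j=\frac{\deg_\tau W_j-\deg_\tau W_{j-1}}{s_j},\]
and consider the smooth function $\Psi_{\mathcal W}=\sum_js_j\phi(\mu_j)$.

We first show that $-\log\det Y-\Psi_{\mathcal W}$ is plurisubharmonic. The action of $Sp(2g,\Z)$ changes $\log\det Y$ by a pluriharmonic function. So we may assume that $W_j$ is spanned by the first $n_j$ basis vectors of $\Z^g$. Let $Y_j$ be obtained from $Y$ by deleting the first $n_j$ rows and columns, and let $S_j$ be the Schur complement of $Y_j$ in $Y_{j-1}$. Then $\deg_\tau W_j=\log\det Y-\log\det Y_j$ and $s_j\mu_j=\log\det S_j$. Therefore
\[-\log\det Y-\Psi_{\mathcal W}=-\log\det Y_l-\sum_js_j\big((\det S_j)^{1/s_j}-1\big).\]
A Schur complement is a concave matrix function of $Y$, and $\det^{1/s}$ is concave and increasing on positive $s\times s$ matrices. So the right side is a convex function of $Y$, and hence is plurisubharmonic in $\tau$.

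Next we glue these functions. Let $Z_{\mathcal W}$ be the set of $\tau$ for which $\Pi_\tau$ interpolates the points $(n_j,\deg_\tau W_j)$ linearly and is constant on $[n_l,g]$. These sets are closed and cover $\mathbb H_g$. The cover is locally finite, since locally only finitely many sublattices have non-negative degree. On $Z_{\mathcal W}$ we have $\Psi=\Psi_{\mathcal W}$. With $\mu_{l+1}=0$, the identity $\phi'(0)=0$ gives
\[d\Psi_{\mathcal W}=\sum_{j=1}^l\big(\phi'(\mu_j)-\phi'(\mu_{j+1})\big)\,d(\deg_\tau W_j).\]
At $\tau\in Z_{\mathcal W}$, the non-zero coefficients correspond exactly to the vertices of $\Pi_\tau$ in $(0,g]$. Vertex sublattices are unique, so $J(\tau)=d\Psi_{\mathcal W}(\tau)$ is the same for all $\mathcal W$ with $\tau\in Z_{\mathcal W}$.

Every point sufficiently close to $\tau$ shares some $Z_{\mathcal W}$ with $\tau$. It follows that $\Psi$ is differentiable with $d\Psi=J$, and that $J$ is locally Lipschitz. The Lipschitz form $J-d\Psi_{\mathcal W}$ vanishes on $Z_{\mathcal W}$, so its derivative vanishes almost everywhere on $Z_{\mathcal W}$. Hence the distributional Hessian of $\Psi$ is locally bounded, and at almost every point it equals the Hessian of some $\Psi_{\mathcal W}$. This proves (i).
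\end{proof}

\section{Applications to Siegel modular varieties}\label{Siegel}
Let $N\geq7$. Let $X$ be either $\C$, with a closed discrete subset $D$, or a smooth projective variety, with a simple normal crossing divisor $D$. Write $D_v$ for the components of $D$. Let $f:X\setminus D\to\mathcal A_g(N)$ be holomorphic and non-constant.

The papers \cite{Rousseau,Cadorel} twist the Bergman metric by the norm of a cusp form. We replace the metric by the covariant (\ref{Covariant}), and the cusp form by $\Psi$. The poles of the covariant and the growth of $\Psi$ are both proportional to the toric rank, so $g$ drops out of the comparison.

\subsection{The covariant of the Higgs field}
Let $G$ be the bundle of Lie algebras of the abelian varieties, with metric $Y^{-1}$. The Higgs field is the form $\theta=\frac12d\tau$ with values in $S^2G$. The curvature of $G$ in a direction $\xi$ is $-\theta(\xi)\theta(\xi)^*$, and the Levi form of $-\log\det Y$ is $|\theta(\xi)|^2$. The local monodromies are unipotent, so $G$ has a canonical extension to $X$. Put $\lambda=-c_1(G)$.

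Near a general point of $D_v=\{z_1=0\}$, the nilpotent orbit theorem \cite{Schmid} gives, in a suitable integral symplectic basis,
\[\tau=\frac{\log z_1}{2\pi i}\begin{pmatrix}B_v&0\\0&0\end{pmatrix}+\tau_0(z).\]
Here $B_v$ is a positive definite integer matrix of size $s_v\geq0$. The matrix $\tau_0$ is holomorphic, and its lower right block has positive imaginary part. The standard basis of $\C^g$ is a frame of the extension of $G$, and $Y^{-1}$ is bounded. The level structure gives $B_v\equiv0\pmod N$, so $\det B_v\geq N^{s_v}$.

If $s_v>0$, let $W$ be spanned by the first $s_v$ basis vectors of $\Z^g$. The inverse of its Gram matrix is a Schur complement of $Y$, equal to $\frac1{4\pi}B_v\log|z_1|^{-2}+O(1)$. So Proposition \ref{Psi}(ii) gives, for every $\epsilon\in(0,1)$,
\begin{equation}\label{Growth}
\Psi\geq(1-\epsilon)\frac{Ns_v}{4\pi}\log|z_1|^{-2}-O(1).
\end{equation}
This is also true when $s_v=0$.

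Apply Lemma \ref{Kempf} to $\theta$ over the field of meromorphic functions on $X$. We obtain saturated subsheaves $G_j\subset G$, weights $a_j\geq0$, and integers $k,m$. The $G_j$ are subbundles outside an analytic set of codimension two. Sections and plurisubharmonic weights extend across such a set, so we ignore it. With $a_{l+1}=0$, put
\[\mathcal L=\bigotimes_j\det(G_j/G_{j-1})^{ka_j}=\bigotimes_j(\det G_j)^{k(a_j-a_{j+1})}.\]
By equivariance, $\beta=Q(\theta^0)$ is a non-zero meromorphic section of $\mathcal L\otimes(\Omega_X^1)^{\otimes m}$, holomorphic off $D$. Evaluating it in a unitary frame adapted to the flag shows that $|\beta|\leq C|\theta|^m$ for a constant $C$.

Since $N>2\pi$, we can choose a number $c$ with
\[\frac{\pi k}N<c<\frac k2.\]

\begin{lem}\label{Twist}
Let $e$ be a local holomorphic frame of $\mathcal L$, and put $w=\log|e|^2-c\Psi$.\\
(i) The section $\beta$ has a pole of order at most $ks_v/4$ along $D_v$.\\
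(ii) On $X\setminus D$ we have $i\partial\bar\partial w\geq(k/2-c)f^*\omega$.\\
(iii) For some $b>k/4$, we have $w\leq bs_v\log|z_1|^2+O(1)$ near a general point of $D_v$.
\end{lem}
\begin{proof}
The residue of $\theta$ has rank $s_v$. Its graded part is a limit of matrices obtained by rescaling rows and columns, so it has rank at most $s_v$. Lemma \ref{TwoBounds}(ii), applied on discs transverse to $D_v$, gives (i).

Let $e_j$ be a frame of $\det G_j$, and let $E_j$ be the orthogonal projection onto $G_j$. Curvature decreases in subbundles, so the Levi form of $\log|e_j|^2$ is at least $\tr(E_j\theta(\xi)\theta(\xi)^*)$. We have $\sum_j(a_j-a_{j+1})E_j=\hat a$, with non-negative coefficients. Hence Lemma \ref{TwoBounds}(i) gives $i\partial\bar\partial\log|e|^2\geq\frac k2f^*\omega$. Now (ii) follows from Proposition \ref{Psi}(i).

Finally, $|e|$ is bounded because $Y^{-1}$ is bounded. Since $cN/(4\pi)>k/4$, part (iii) follows from (\ref{Growth}).
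\end{proof}

\subsection{Entire curves and subvarieties}
\begin{prop}\label{NoCurves}
For $N\geq7$, every holomorphic map to $\mathcal A_g(N)$ from the complement of a closed discrete subset of $\C$ is constant.
\end{prop}
\begin{proof}
Suppose not, and use the construction above with $X=\C$ and $|dz|=1$. Put $u=\log|\beta|^2-c\Psi$. By Lemma \ref{Twist}(i) and (iii), $u$ is bounded above near each point of $D$. By Lemma \ref{Twist}(ii) and $\Psi\geq0$, on $\C\setminus D$ we have
\[\partial_z\partial_{\bar z}u\geq(k/2-c)|\theta|^2\geq c'e^{u/m}\]
for some $c'>0$. So $u$ extends to a subharmonic function on $\C$ with $\partial_z\partial_{\bar z}u\geq c'e^{u/m}$ as distributions.

Apply the Ahlfors--Schwarz lemma for singular metrics \cite[Lemma 3.2]{Demailly} on discs of radius $\rho$. It bounds $e^{u/m}$ at the center by a constant times $\rho^{-2}$. Letting $\rho\to\infty$ gives $\beta=0$, a contradiction.
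\end{proof}

As in \cite{Bru1}, we pass from the cotangent bundle to the canonical bundle by the theorem of Campana and P\u aun.

\begin{prop}\label{GeneralType}
Let $N\geq7$, let $X$ be projective, and suppose that $f$ is generically finite onto its image. Then the class
\[K_X-\frac2g\Big(1-\frac{2\pi}N\Big)\lambda\]
is pseudo-effective, and $X$ is of general type.
\end{prop}
\begin{proof}
Put $\mathcal M=\mathcal L^{-1}\big(-\sum_v\frac{ks_v}4D_v\big)$. By Lemma \ref{Twist}(i), $\beta$ gives a non-zero map $\mathcal M\to(\Omega_X^1)^{\otimes m}$. Let $\zeta_v$ be local equations of the $D_v$. The functions
\[w+\Big(\frac k2-c\Big)\log\det Y-\sum_v\frac{ks_v}4\log|\zeta_v|^2\]
are local weights for the class $c_1(\mathcal M)-(k/2-c)\lambda$. By Lemma \ref{Twist}, they are plurisubharmonic off $D$ and bounded above near its general points. Here we use that $\det Y=O(|\log|z_1||^{s_v})$ along $D_v$. So the weights extend, and this class is pseudo-effective.

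By Proposition \ref{NoCurves}, $X$ is not uniruled. Hence $K_X$ is pseudo-effective \cite{BDPP}. Campana and P\u aun \cite{CP} show that every torsion-free quotient of $\Omega_X^1$ then has pseudo-effective determinant. So for each movable curve class $\alpha$, the maximal $\alpha$-slope of a subsheaf of $\Omega_X^1$ is at most $K_X\cdot\alpha$.

Maximal slopes add under tensor products \cite{GKP}, which gives $\mathcal M\cdot\alpha\leq mK_X\cdot\alpha$. The pseudo-effective cone is dual to the movable cone \cite{BDPP}. Therefore $mK_X-(k/2-c)\lambda$ is pseudo-effective.

The class $\lambda$ is big, since it is pulled back from an ample class on $\mathcal A_g(N)^*$ by a generically finite morphism \cite[Chapter V]{FC}. Now use (\ref{Degree}) and let $c$ tend to $\pi k/N$. This proves the first claim, and the second follows because $N>2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SiegelIntro}]
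Let $N\geq7$. The compactification $\mathcal A_g(N)^*$ is a finite union of locally closed strata isomorphic to $\mathcal A_{g'}(N)$, with $0\leq g'\leq g$ \cite[Chapter V]{FC}.

An entire curve maps the complement of a closed discrete set into one stratum. So it is constant by Proposition \ref{NoCurves}. A compact complex space without entire curves is Kobayashi hyperbolic \cite{Brody}, which gives (2). A subvariety has a dense open subset in one stratum, and Proposition \ref{GeneralType} applies to a resolution. This gives (3).

If $N\leq6$, the modular curve $X(N)$ has genus at most one. The map $\tau\mapsto\diag(\tau,i,\dots,i)$ induces a non-constant morphism $X(N)\to\mathcal A_g(N)^*$. Its image contradicts both (2) and (3).
\end{proof}

\end{document}
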